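\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\su}{{\mathfrak{su}}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Or}{{\rm O}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\G}{{\rm G}_2}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}{\widetilde\nabla}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\begin{document}

\title[Stable proper nearly parallel ${\rm G}_2$ manifolds]{Linearly stable proper nearly parallel ${\rm G}_2$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

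\begin{abstract}
We construct closed simply connected proper nearly parallel ${\rm G}_2$ manifolds, of infinitely many homotopy types, whose Einstein metrics are strictly stable and are attractors for the Ricci flow. Their second Betti number is one. They are obtained from the Aloff-Wallach space $N_{1,1}$ by collapsing a circle, dividing by an involution and gluing in a family of Atiyah-Hitchin manifolds. The Killing spinor is found last, as a consequence of stability.
\end{abstract}

\maketitle

\section{\bf Introduction}

The subject of this article is the stability of Einstein metrics with a real Killing spinor. A closed manifold with a parallel spinor is always linearly semistable \cite{DWW05}. For real Killing spinors the results of \cite{WW18}, \cite{SWW20} and \cite{SWW22} point the other way, and they raise the question whether such a metric must be unstable unless it has constant curvature. We consider the $7$-dimensional metrics whose cone has holonomy $\Spin(7)$, and show that for these the answer is no.

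A survey of the notions of stability can be found in \cite{ScS25}. Let $(M,g)$ be a closed Einstein manifold with Einstein constant $E>0$, and let $\Delta_L$ be its Lichnerowicz Laplacian. A symmetric $2$-tensor is {\em TT} if it is trace-free and divergence-free. The metric is {\em strictly stable} if
\begin{equation}\label{stable}
\langle (\Delta_L-2E)h,h\rangle_{L^2}>0
\end{equation}
for all TT-tensors $h\neq0$, and {\em linearly unstable} if the left side is negative for some TT-tensor. Suppose that $g$ is strictly stable and that the first positive eigenvalue of the Laplacian on functions exceeds $2E$. Then $g$ is {\em dynamically stable} \cite{Kr20}: the normalized Ricci flow starting close to $g$ stays close to $g$, modulo diffeomorphisms.

A $7$-manifold with a real Killing spinor is called {\em nearly parallel $\G$}. If it is closed, simply connected and not round, then it is either Sasaki Einstein or {\em proper}. In the proper case the Killing spinor is unique up to scale and the metric cone has holonomy $\Spin(7)$ \cite{Ba93}, \cite{FKMS97}. Semmelmann, Wang and Wang \cite{SWW22} proved that a nearly parallel $\G$ manifold is linearly unstable if $b_3>0$, and that a Sasaki Einstein manifold is linearly unstable if $b_2>0$. The classical proper examples are all unstable. For the squashed $3$-Sasakian metrics this is seen from the canonical variation \cite[9.72]{Be87}, for the Aloff-Wallach spaces it is proved in \cite{WW18}, and for the Berger space in \cite{SWW22}. A further proper example was constructed recently by Salamon and Singhal \cite{SaS26}. To our knowledge no simply connected proper example has been shown to be stable. Our result is:

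\begin{thm}\label{main}
For every sufficiently large odd integer $k$ there is a closed simply connected $7$-manifold $M_k$ with a proper nearly parallel $\G$ metric $g_k$, $\Ric=6g_k$, such that
\begin{enumerate}
\item[(a)] all eigenvalues of $\Delta_L$ on trace-free symmetric $2$-tensors, and all positive eigenvalues of the Laplacian on functions, are larger than $2E=12$;
\item[(b)] $b_2(M_k)=1$ and $b_3(M_k)=0$, and the $M_k$ belong to infinitely many homotopy types.
\end{enumerate}
In particular $g_k$ is strictly stable and dynamically stable.
\end{thm}

Thus holonomy $\Spin(7)$ of the cone does not force instability. Moreover, $b_3$ cannot be replaced by $b_2$ in the criterion of \cite{SWW22} for nearly parallel $\G$ manifolds. A stable Sasaki Einstein $7$-manifold is a rational homology sphere by \cite{SWW22}, and we see that this fails for proper structures. By the instability results just quoted, the metrics $g_k$ are neither homogeneous nor squashed $3$-Sasakian. Being strictly stable, they are isolated in the Einstein moduli space, and their conformal classes are local maxima of the Yamabe constant (see \cite{ScS25}).

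We start from the $3$-Sasakian space $N_{1,1}$, which is unstable and is a circle bundle over the flag manifold $Z$. We find an involution $\sigma$ that reverses the circle, such that no destabilizing direction is invariant under both $\sigma$ and the circle. Its fixed set in $Z$ is a $3$-sphere $L$. We replace $N_{1,1}$ by a circle bundle over $Z\setminus L$ with very short fibres, divide by $\sigma$, and fill in a copy of the Atiyah-Hitchin manifold over each point of $L$. This kills the fundamental group. Since the Atiyah-Hitchin metric has no decaying deformations, it creates no small eigenvalues. So the low spectrum of the new manifold is the invariant low spectrum of $N_{1,1}$, and this yields both the Einstein metric and its stability. At this stage the metric only has an approximate Killing spinor. We show that if there were no exact one, $N_{1,1}$ would have an invariant infinitesimal Einstein deformation.

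This use of the Atiyah-Hitchin manifold is known in physics as the lift of an orientifold $6$-plane \cite{Sen97}. It was made rigorous for K3 surfaces by Foscolo \cite{Fo19}; see also the complete $\G$ manifolds of dihedral type of Foscolo, Haskins and Nordstr\"om \cite{FHN26}. Another model for us was the family of $3$-Sasakian manifolds that Grove, Wilking and Ziller \cite{GWZ08} obtained from Hitchin's self-dual Einstein orbifolds. The link between Einstein deformations and spinor-valued $1$-forms goes back to M. Wang \cite{Wa91}. Our method does not reach nearly K\"ahler $6$-manifolds, and we do not know whether one of non-constant curvature can be stable.

\section{\bf Spinor-valued $1$-forms on nearly parallel $\G$ manifolds}\label{spinors}

A $\G$-structure $\varphi$ on a $7$-manifold determines a metric $g$, a cross product $P$, a spin structure and a unit spinor $s_\varphi$. The spinor bundle is $\R s_\varphi\oplus TM\cdot s_\varphi$, with
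$$X\cdot Y\cdot s_\varphi=P(X,Y)\cdot s_\varphi-g(X,Y)s_\varphi .$$
In this way spinors and spinor-valued forms are identified with tensors. Put $\tn_X=\nabla_X-\frac12X\cdot$. This is a metric connection, and $\varphi$ is nearly parallel if $\tn s_\varphi=0$. In that case $\Ric=6g$. We work in a local orthonormal frame $\{e_i\}$ and sum over repeated indices.

Suppose that $\Ric=6g$. Let $D$ denote the Dirac operator, on spinors as well as on spinor-valued $1$-forms $\Psi=(\Psi_i)$, and let $R_{il}$ be the curvature of the spinor bundle. On both bundles
\begin{equation}\label{tilde}
\tn^*\tn=\nabla^*\nabla+D+\tfrac74 .
\end{equation}
On spinors this equals $(D+\frac72)(D-\frac52)$. On spinor-valued $1$-forms the Weitzenb\"ock formula is
\begin{equation}\label{weitz}
(D^2\Psi)_i=(\nabla^*\nabla\Psi)_i+\tfrac{21}2\Psi_i-2R_{il}\Psi_l .
\end{equation}
If $\varphi$ is nearly parallel and $h$ is a TT-tensor, set $\Psi^h_i=h_{ij}e_j\cdot s_\varphi$. Then \eqref{weitz} gives the formula of \cite{Wa91}, \cite{Wan17}:
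\begin{equation}\label{wang}
(D+\tfrac52)(D-\tfrac72)\Psi^h=\Psi^{(\Delta_L-12)h}.
\end{equation}
The operator on the left is $(D-\frac12)^2-9$, so $\Delta_L\geq3$ on TT-tensors.

\begin{prop}\label{RS}
Let $(M,\varphi)$ be a closed nearly parallel $\G$ manifold and $\Gamma$ a group of automorphisms. Assume that \eqref{stable} holds for all $\Gamma$-invariant TT-tensors $h\ne0$. Then every $\Gamma$-invariant solution of
\begin{equation}\label{RSeq}
e_i\cdot\Psi_i=0,\qquad D\Psi=-\tfrac52\Psi
\end{equation}
vanishes.
\end{prop}

\begin{proof}
Write $s=s_\varphi$ and $\Psi_i=a_is+t_{ij}e_j\cdot s$. The Killing equation gives $R_{il}s=\frac12(e_l\cdot e_i+\delta_{il})\cdot s$, and hence $\langle R_{il}\Psi_l,s\rangle=-\frac12a_i$. Since $\tn s=0$, we obtain from \eqref{tilde} and \eqref{weitz}
$$(\nabla^*\nabla a)_i=\langle(\tn^*\tn\Psi)_i,s\rangle=\big(\tfrac{25}4-\tfrac{21}2-1-\tfrac52+\tfrac74\big)a_i=-6a_i .$$
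Therefore $a=0$.

The first equation in \eqref{RSeq} now says that $t=h+w$, with $h$ symmetric and trace-free and $w\in\Lambda^2_{14}$. From $e_i\cdot(D\Psi)_i=-D(e_i\cdot\Psi_i)-2\nabla_i\Psi_i$ we get $\nabla_i\Psi_i=0$, that is, $\nabla_it_{ij}=0$. Furthermore $(D\Psi)_i=\nabla_mt_{ij}\,e_m\cdot e_j\cdot s+\frac52\Psi_i$. So the second equation in \eqref{RSeq} becomes
\begin{equation}\label{curl}
\nabla_jt_{ij}=0,\qquad \varphi_{mjl}\nabla_mt_{ij}=-5t_{il}.
\end{equation}
Both divergences of $t$ vanish, so $h$ is an invariant TT-tensor. Pairing \eqref{wang} with $\Psi$ gives $\langle(\Delta_L-12)h,h\rangle_{L^2}=0$, and thus $h=0$.

It remains to exclude $w$. By \eqref{curl} we have $-5|w|^2=\varphi_{mjl}(\nabla_mw_{ij})w_{il}$. Let $P_m=P(e_m,\cdot)$. The canonical $\G$ connection $\bar\nabla$ differs from $\nabla$ in the direction $e_m$ by $\pm\frac13P_m$. If $\nabla$ is replaced by $\bar\nabla$, the right side vanishes, because the $\G$-module $\R^7\otimes\Lambda^2_{14}$ does not contain $\Lambda^2_{14}$. Using $\sum P_m^2=-6$ and $|P_mw|=|wP_m|$ we conclude
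$$5|w|^2\leq\tfrac13\sum_m\big|[P_m,w]\big|\,|wP_m|\leq\tfrac23\sum_m|wP_m|^2=4|w|^2 .$$
Hence $w=0$.
\end{proof}

\section{\bf The Aloff-Wallach space $N_{1,1}$}\label{AW}

Give $\CP^2$ the Fubini-Study metric with Einstein constant $12$, and the orientation opposite to the complex one. Then $W^+=0$, and the K\"ahler form $\kappa$ lies in $\Lambda^2_-$. The $\SO(3)$-bundle of frames of $\Lambda^2_+$ is the $3$-Sasakian manifold $S=N_{1,1}$; see \cite[Ch.~13]{BG08} for what follows. The cone over $S$ is hyperk\"ahler, with complex structures $I_a$ and K\"ahler forms $\omega_a$, $a=1,2,3$. Let $\cE=r\partial_r$. The unit Killing fields $\xi_a=I_a\cE$ on $S$ generate the $\SO(3)$ action, and their orbits have length $\pi$.

The Killing fields of $S$ form the algebra $\su(3)\oplus\so(3)$. The map
\begin{equation}\label{moment}
\su(3)\otimes\R^3\longrightarrow C^\infty(S),\qquad (K_1,K_2,K_3)\longmapsto g(K_a,\xi_a),
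\end{equation}
is non-zero and equivariant on an irreducible representation. So it is injective, and its image consists of functions of mean zero.

The Kaluza-Klein spectrum of $S$ was computed in the physics literature \cite{Te00}. We give a direct proof of the part that we need.

\begin{prop}\label{specS}
Every TT-eigentensor of $\Delta_L$ on $S$ with eigenvalue at most $12$ is a linear combination of the three tensors $h_a=\kappa(\cdot,I_a\cdot)$.
\end{prop}

\begin{proof}
A homogeneous tensor on the cone has {\em rate} $\nu$ if its norm scales like $r^\nu$. We use three standard consequences of separation of variables. First, there is no non-zero harmonic $1$-form of rate $\nu\in(-6,0)$, since $\Delta=\nabla^*\nabla$ on $1$-forms and $\nu(\nu+6)<0$. Second, for a coclosed $p$-form $\beta$ on $S$, the form $r^{\nu+p}\beta$ is harmonic if and only if $\Delta\beta=(\nu+p)(\nu+6-p)\beta$. Third, if $u$ is a TT-tensor on $S$ with $\Delta_Lu=(12+\nu(\nu+6))u$, then $r^{\nu+2}u$ lies in the kernel of the Lichnerowicz Laplacian of the cone.

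Let $u$ be an eigentensor as in the statement. Its eigenvalue is at least $3$, so we may take $\nu\in[-3,0]$. Decompose
$$r^{\nu+2}u=u_0+\alpha_a(\cdot,I_a\cdot),$$
where the trace-free symmetric tensor $u_0$ and the $2$-forms $\alpha_a$ are invariant under $I_1,I_2,I_3$. The Lichnerowicz Laplacian commutes with parallel bundle maps. Hence the $\alpha_a$ and $\alpha_0=u_0(I_1\cdot,\cdot)$ are harmonic $2$-forms of rate $\nu$.

Let $\gamma$ be any of these four forms. Then $d^*\gamma$ is harmonic of rate $\nu-1$, so it vanishes. We have $\nabla\cE={\rm id}$, and $\cE$ is annihilated by the curvature. It follows that $\cE\lrcorner\,\gamma$ is harmonic and coclosed, and it has no radial part. It therefore comes from a coclosed $1$-form on $S$ with eigenvalue $(\nu+2)(\nu+6)\le12$. On coclosed $1$-forms $\Delta\geq12$, with equality only for Killing fields. Thus $\cE\lrcorner\,\gamma=r^2K^\flat$ for a Killing field $K$, which is zero if $\nu<0$. If $\gamma$ is primitive and of type $(1,1)$ for $I_b$, the same calculation shows that $\gamma(\cE,I_b\cE)=r^2g(K,\xi_b)$ is a harmonic function. In that case $g(K,\xi_b)$ has mean zero, so $K$ has no $\xi_b$-component in $\su(3)\oplus\so(3)$.

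For $\gamma=\alpha_0$ this applies with $b=1$, while $g(K,\xi_2)=g(K,\xi_3)=0$ by the invariance of $u_0$. So $K=0$ by \eqref{moment}. Then $u_0$ vanishes on the quaternionic line through $\cE$. On the orthogonal line it is a multiple of the metric, and since it is trace-free, $u_0=0$. For $\gamma=\alpha_a$ with $a\ge1$ the remark applies to every $b$, so the corresponding Killing field $K_a$ lies in $\su(3)$. As $u(\cE,\cE)=0$, we have $g(K_a,\xi_a)=0$, and \eqref{moment} gives $K_1=K_2=K_3=0$.

Consequently each $\alpha_a$ comes from a coclosed $2$-form $\alpha$ on $S$ which is horizontal and anti-self-dual over $\CP^2$, and which satisfies $\Delta\alpha=\mu\alpha$ with $\mu=(\nu+2)(\nu+4)\leq8$. We may assume that $\alpha$ lies in the isotypic component of spin $j\in\Z$ for $\SO(3)$. The horizontal divergence of $\alpha$ vanishes, and by anti-self-duality so does the horizontal part of $d\alpha$. Therefore
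$$\mu\|\alpha\|^2=\sum_a\|L_{\xi_a}\alpha\|^2=4j(j+1)\|\alpha\|^2,$$
and $j\leq1$. If $j=0$, then $\alpha$ is a harmonic form on $\CP^2$, that is, a multiple of $\kappa$.

If $j=1$, then $\alpha$ corresponds to closed and coclosed anti-self-dual $2$-forms on $\CP^2$ with values in $\Lambda^2_+$. On $\Lambda^2_-\otimes\Lambda^2_+$ the Lichnerowicz Laplacian is the sum of the twisted Hodge Laplacian and the Weitzenb\"ock endomorphism of $\Lambda^2_+$. The latter is $\frac13{\rm scal}=16$, because $W^+=0$. But the eigenvalues of $\Delta_L$ on the symmetric space $\CP^2$ are Casimir eigenvalues of ${\rm PSU}(3)$. The smallest positive one belongs to the adjoint representation and equals $24$. So this case does not occur.
\end{proof}

The circle generated by $\xi=\xi_1$ acts freely on $S$. Let $\eta$ be the $1$-form dual to $\xi$. The quotient $Z$ is the manifold of triples $(l_1,l_2,l_3)$ of orthogonal lines in ${\mathbb C}^3$, which projects to $\CP^2$ by $l_3$. It is K\"ahler Einstein with Einstein constant $8$. With $x_i=c_1(l_i)$, the Euler class of $S\to Z$ is $e=[d\eta]/\pi=\pm(x_1-x_2)$.

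Let $\sigma$ be the product of the rotation by $\pi$ about the second axis in $\SO(3)$ with $\iota={\rm diag}(-1,-1,1)\in\SU(3)$. This is an involution of $S$ with $\sigma^*\eta=-\eta$ and $\sigma^*\kappa=\kappa$. Together with the circle it generates a group $\Or(2)$. On $Z$ it acts by
$$\sigma(l_1,l_2,l_3)=(\iota l_2,\iota l_1,\iota l_3).$$
A fixed point is determined by a line $l_1$ orthogonal to $\iota l_1$, that is, by $l_1=[v:1]$ with $|v|=1$. So the fixed set $L\subset Z$ is a $3$-sphere.

The parallel form $\frac12(\omega_2^2+\omega_3^2-\omega_1^2)$ is an $\Or(2)$-invariant $\Spin(7)$-structure on the cone. Its contraction with $\partial_r$ is, up to sign, an $\Or(2)$-invariant nearly parallel $\G$-structure $\varphi_S$ which induces the $3$-Sasakian metric.

\begin{cor}\label{invariant}
On $\Or(2)$-invariant tensors on $S$ the following hold.
\begin{enumerate}
\item[(a)] The positive eigenvalues of $\Delta$ on functions are at least $16$.
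\item[(b)] All eigenvalues of $\Delta_L$ on trace-free symmetric $2$-tensors exceed $12$.
\item[(c)] The equations \eqref{RSeq} have only the zero solution.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is the Lichnerowicz-Matsushima bound on the K\"ahler Einstein manifold $Z$. For (b), let $u$ be an invariant trace-free eigentensor with eigenvalue at most $12$. The divergence $\delta$ commutes with the Laplacians, so $d^*\delta u=0$ by (a). Then $\delta u$ is Killing, and $\|\delta u\|^2=\langle u,\delta^*\delta u\rangle=0$. By Proposition \ref{specS}, $u$ is a combination of the $h_a$. The circle rotates $h_2$ and $h_3$, and $\sigma^*h_1=-h_1$, so $u=0$. Part (c) follows from (b) and Proposition \ref{RS}.
\end{proof}

\section{\bf The Atiyah-Hitchin manifold}\label{AH}

Let $N$ be the moduli space of centred $\SU(2)$ monopoles of charge two. We use the following facts; see \cite{AH88} and the summary in \cite{Fo19}.
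\begin{enumerate}
\item[(i)] $N$ is a complete hyperk\"ahler $4$-manifold, homotopy equivalent to $\R{\mathbb P}^2$. We orient it so that its K\"ahler forms $\omega_i^N$ are self-dual.
\item[(ii)] The end of $N$ has a double cover which is the circle bundle of degree $-4$ over the complement of a ball in $\R^3$. The deck transformation covers $y\mapsto-y$ and reverses a connection form $\theta_N$, which has period $2\pi$ and curvature $d\theta_N=-2\,{\rm vol}_{S^2}$. For $(i,j,l)$ cyclic,
$$\omega_i^N=\theta_N\wedge dy_i+\big(1-\tfrac2{|y|}\big)\,dy_j\wedge dy_l$$
up to terms which decay exponentially with all their derivatives. In particular the curvature is $O(|y|^{-3})$.
\item[(iii)] The cross-section of the end is $S^3/Q_8$, where $Q_8$ is the quaternion group. The circle fibre represents the generator of $\pi_1(N)=\Z_2$.
\item[(iv)] $N$ has no non-zero square integrable harmonic $2$-form \cite{Hi00}, \cite{HHM04}.
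\end{enumerate}
From now on $\delta$ denotes the number $\frac34$. In this section $\rho$ is a positive function on $N$ which equals $|y|$ on the end.

\begin{lemma}\label{liouville}
Let $\lambda\geq0$, and let $u$ be a tensor of rank at most two on $\R^3\times N$ with $(\Delta_L+\lambda)u=0$ and $|u|\leq C\rho^{-\delta}$. Then $u=0$.
\end{lemma}

\begin{proof}
The bundle $\Lambda^2_+$ of $N$ is trivialized by parallel forms, and ${\rm Sym}^2_0=\Lambda^2_+\otimes\Lambda^2_-$. So the equation splits into equations $(\Delta_{\R^3}+\Delta_N+\lambda)u=0$, where $\Delta_N\geq0$ is the Hodge Laplacian on functions, on $1$-forms or on $\Lambda^2_-$.

We first remove the factor $\R^3$, by a standard argument (compare \cite[Appendix A]{Wal13}). Let $w$ be a compactly supported section over $N$. Let $f$ be a function on $\R^3$ whose Fourier transform is smooth and has compact support in $\{|\zeta|^2+\lambda>0\}$. Define $v$ by
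$$\hat v(\zeta)=\hat f(\zeta)\,(\Delta_N+|\zeta|^2+\lambda)^{-1}w .$$
For $t>0$ the resolvent $(\Delta_N+t)^{-1}$ preserves $L^2$ spaces with a sufficiently small exponential weight. So $v$ decays rapidly on $\R^3$ and exponentially on $N$, and integration by parts gives $\langle u,fw\rangle=0$. Hence $u=0$ if $\lambda>0$. If $\lambda=0$, the Fourier transform of $u$ is supported at $\zeta=0$. Being bounded, $u$ is then constant along $\R^3$, and $\Delta_Nu=0$.

On functions and $1$-forms $\Delta_N=\nabla^*\nabla$, and the maximum principle gives $u=0$. Let $u$ be an anti-self-dual $2$-form. Balls in $N$ have cubic volume growth, so a cut-off at radius $R$ gives $\int_{\rho<R}|du|^2\le CR^{1-2\delta}$. Thus $u$ is closed. The refined Kato inequality $|\nabla u|^2\geq\frac32\big|d|u|\big|^2$ of \cite{Se91} now shows that
$$\Delta|u|^{1/2}\leq C\rho^{-3}|u|^{1/2}$$
in the weak sense. For $0<c<1$ the function $\rho^{-c}$ satisfies the opposite inequality far out on the end. We compare with $C'\rho^{-7/8}+t\rho^{-1/4}$ and let $t\to0$. This gives $|u|=O(\rho^{-7/4})$. So $u$ is square integrable, and it vanishes by (iv).
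\end{proof}

The lemma also applies to the operator $D^2$ on spinor-valued $1$-forms, for the product $\G$-structure on $\R^3\times N$. Indeed $s_\varphi$ is then parallel, and the identification of Section \ref{spinors} turns $D^2$ into $\Delta_L$ on $1$-forms and $2$-tensors.

\section{\bf The manifolds $M_k$}\label{Mk}

Write $\varphi_S=\eta\wedge\omega+\psi$, with forms $\omega$ and $\psi$ on $Z$. Then $\sigma^*\omega=-\omega$ and $\sigma^*\psi=\psi$. The horizontal lift of $TL$ is the fixed space of an involution preserving $\varphi_S$, so it is associative. Choose an oriented orthonormal coframe $e^1,e^2,e^3$ on $L$. The group $\G$ acts simply transitively on pairs consisting of an oriented orthonormal frame of an associative plane and a unit normal vector. Hence there is a trivialization of the normal bundle of $L$, with normal coordinates $y\in\R^3$, such that along $L$
\begin{equation}\label{normalform}
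\varphi_S=e^{123}-\sum_{(ijl)} e^i\wedge(\eta\wedge dy_i+dy_j\wedge dy_l).
\end{equation}
On a small tube $U=L\times\{|y|<r_0\}$ the involution is $y\mapsto-y$. The form $d\eta$ is odd under $\sigma$, so its pull-back to $L$ vanishes. Radial integration gives an odd $1$-form $a=O(|y|)$ on $U$ with $da=d\eta$.

The manifold $Z^\circ=Z\setminus L$ is simply connected. The exact sequence of the pair $(Z,Z^\circ)$ gives
$$H^2(Z^\circ)\cong H^2(Z)\oplus\Z,\qquad H^3(Z^\circ)=0,\qquad H^4(Z^\circ)=H^4(Z),$$
where the summand $\Z$ is detected by the degree on a small $2$-sphere linking $L$. Choose a class $b_0$ of degree $1$. The involution reverses the linking sphere, so $b=b_0-\sigma^*b_0$ is odd and has degree $2$. Represent $-4\pi b$ by an odd closed $2$-form $\Theta$ on $Z^\circ$ which equals $-2\,{\rm vol}_{S^2}$ on $U\setminus L$.

Put $\eps=\frac1{2k}$, and let $Y_k\to Z^\circ$ be the circle bundle with Euler class $e_k=ke-2b$. It has a connection form $\theta$ of period $2\pi\eps$ with
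$$d\theta=d\eta+\eps\,\Theta .$$
Let $N_\eps$ be $N$ with all lengths multiplied by $\eps$. We keep the notation $y$, $\theta_N$, $\omega_i^N$ for the rescaled objects. Since $U\setminus L$ is simply connected, the connection $\theta-a$ identifies the part of $Y_k$ over $U\setminus L$ with the product of $L$ and the circle bundle in (ii). Thus $\theta=\theta_N+a$ there.

The curvature of $\theta$ is odd, so $\sigma$ lifts to a map of $Y_k$ which reverses $\theta$. The lift is unique up to a constant rotation, and we choose it to agree with the deck transformation in (ii) over $U\setminus L$. Its square is then a constant rotation which is trivial over $U\setminus L$. So the lift is a free involution, which we again call $\sigma$. Fix a large number $R$ and define, for large $k$,
$$M_k=\big(Y_k\setminus\{|y|\leq R\eps\}\big)/\sigma\ \cup\ L\times\big(N_\eps\setminus\{|y|\geq r_0\}\big),$$
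where the two pieces are identified along $R\eps<|y|<r_0$.

\begin{lemma}\label{topology}
For large odd $k$ the manifold $M_k$ is simply connected, with $b_2=1$ and $b_3=0$. There is an integer $m$, independent of $k$, such that $H^4(M_k;\Z[\frac12])$ has order $|3k+2m|$.
\end{lemma}

\begin{proof}
The class $e_k$ has degree $-4$ on the linking sphere and is congruent to $e$ modulo $2$. So it is primitive, $Y_k$ is simply connected, and $\pi_1(Y_k/\sigma)=\Z_2$. The overlap of the two pieces has fundamental group $Q_8$, which maps onto the fundamental groups of both pieces. The circle fibre lies in the kernel of the first map but, by (iii), not in that of the second. The two kernels therefore generate $Q_8$, and $\pi_1(M_k)=1$.

Now use coefficients in $\Z[\frac12]$, and mark the eigenspaces of $\sigma$ by $\pm$. The involution interchanges $x_1$ and $x_2$. Hence $H^2(Z^\circ)^+$ is generated by $x_3$, $H^2(Z^\circ)^-$ by $e$ and $b$, and $H^4(Z^\circ)^+$ by $x_3^2$. We have $e^2=-3x_3^2$ and $eb=mx_3^2$ for an integer $m$. Since $\sigma$ reverses the fibres, the Gysin sequence gives $H^2(Y_k)^+=H^2(Z^\circ)^+$ and
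$$0\longrightarrow H^3(Y_k)^+\longrightarrow H^2(Z^\circ)^-\xrightarrow{\ e_k\ }H^4(Z^\circ)^+\longrightarrow H^4(Y_k)^+\longrightarrow0 .$$
With these coefficients $L\times N$ has the cohomology of $L$, and the overlap has that of $L\times S^3$. The Mayer-Vietoris sequence gives $b_2=1$ and
$$H^3(Y_k)^+\longrightarrow H^3(S^3/Q_8)\longrightarrow H^4(M_k)\longrightarrow H^4(Y_k)^+\longrightarrow0 .$$
Up to a unit, the first map sends a class to the degree of its image in $H^2(Z^\circ)^-$. So the order of $H^4(M_k)$ is that of the cokernel of
$$H^2(Z^\circ)^-\longrightarrow H^4(Z^\circ)^+\oplus\Z[\tfrac12],\qquad c\longmapsto(e_kc,\deg c).$$
This map sends $e$ to $(-(3k+2m)x_3^2,0)$, and $\deg b=2$ is a unit. Its cokernel thus has order $|3k+2m|$, and $b_3=b_4=0$.
\end{proof}

Next we define an approximately nearly parallel $\G$-structure. Consider the $3$-forms
\begin{gather*}
\varphi^{\rm out}=\theta\wedge\omega+\psi,\qquad \varphi^{\rm in}=e^{123}-\sum_i e^i\wedge\omega_i^N,\\
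\varphi^0=e^{123}-\sum_{(ijl)}e^i\wedge(\theta_N\wedge dy_i+dy_j\wedge dy_l).
\end{gather*}
They are defined on the first piece of $M_k$, on the second piece, and on the overlap, respectively. Let $\chi_1$ be a cut-off function of $|y|/\eps$ which vanishes near $|y|=R\eps$ and is $1$ for $|y|\geq2R\eps$. Let $\chi_2$ be a cut-off function of $|y|$ which is $1$ for $|y|\leq r_0/2$ and vanishes near $|y|=r_0$. On the overlap put
$$\bar\varphi_k=\varphi^0+\chi_1(\varphi^{\rm out}-\varphi^0)+\chi_2(\varphi^{\rm in}-\varphi^0),$$
and extend this by $\varphi^{\rm out}$ and $\varphi^{\rm in}$ to all of $M_k$.

Let $\rho$ be the continuous function on $M_k$ which equals $|y|$ on the overlap and is locally constant elsewhere. Every point $p$ lies in a chart of size comparable to $\rho(p)$, provided that we unwind the circle when $\rho(p)$ is large compared with $\eps$. This means that we pass to the universal cover of the part of $Y_k$ over a ball of radius $c\rho(p)$ in $Z^\circ$. All local estimates below are made in these charts. We write $u=O(f)$ if $\rho^j|\nabla^ju|\leq C_jf$ for all $j$, with constants independent of $k$. By \eqref{normalform} and (ii),
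$$\varphi^{\rm out}-\varphi^0=O(\rho),\qquad\varphi^{\rm in}-\varphi^0=O(\eps/\rho).$$
So $\bar\varphi_k$ is a $\G$-structure if $r_0$ is small and $R$ and $k$ are large. Its metric $\bar g_k$, rescaled by $\rho(p)^{-2}$, has uniformly bounded geometry in the charts.

\begin{lemma}\label{error}
We have $\Ric(\bar g_k)-6\bar g_k=O(\eps\rho^{-2})$ and $\tn s_{\bar\varphi_k}=O(\eps\rho^{-1})$.
\end{lemma}

\begin{proof}
In a chart on $Y_k$ with fibre coordinate $t$ we can write $\theta=dt+a+\eps A$, where $da=d\eta$, $dA=\Theta$ and $A=O(\rho^{-1})$. The form $(dt+a)\wedge\omega+\psi$ is locally isomorphic to $\varphi_S$, and we denote it by the same symbol. In a chart over $U$ choose coordinates $z_i$ on $L$ with $e^i=dz_i+O(\rho)$. Replacing $e^i$ by $dz_i$ turns $\varphi^{\rm in}$ into the torsion-free structure $\varphi_N$ of $\R^3\times N_\eps$. Replacing also $\theta_N$ by $dt$ turns $\varphi^0$ into a constant form $\varphi_c$. We have $\varphi_S-\varphi_c=O(\rho)$ and $\varphi_N-\varphi_c=O(\eps/\rho)$. Products of terms of these two sizes are $O(\eps)$, so
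\begin{equation}\label{regions}
\bar\varphi_k=O(\eps)+\begin{cases}\varphi_N&\text{if }\rho\leq2R\eps,\\ \varphi_S+\varphi_N-\varphi_c&\text{if }2R\eps\leq\rho\leq r_0/2,\\ \varphi_S&\text{if }\rho\geq r_0/2.\end{cases}
\end{equation}
In the first and third regions the claims follow at once.

In the middle region we use that the Ricci tensor is a smooth function of the $2$-jet of the $3$-form. Its second difference is bounded by the product of the increments, so
$$\Ric(\varphi_S+\varphi_N-\varphi_c)-\Ric(\varphi_S)-\Ric(\varphi_N)+\Ric(\varphi_c)=O(\rho^{-2}\cdot\rho\cdot\eps/\rho).$$
The last two terms on the left vanish, and $\Ric(\varphi_S)=6\bar g_k+O(\eps/\rho)$. This proves the first estimate. The same argument, with one derivative less, proves the second.
\end{proof}

\section{\bf Stable Einstein metrics on $M_k$}\label{Einstein}

Fix a H\"older exponent. Let $\|u\|_{j,\beta}$ be the supremum over $p\in M_k$ of $\rho(p)^\beta$ times the scale invariant H\"older norm of order $j$ of $u$ in the chart at $p$. Thus $\|u\|_{j,\beta}$ controls $\rho^{\beta+i}|\nabla^iu|$ for $i\leq j$. All the linear theory that we need is contained in the next statement.

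\begin{prop}\label{limit}
Let $k\to\infty$ along a sequence, and let $\varphi_k$ be $\G$-structures on $M_k$ with $\|\varphi_k-\bar\varphi_k\|_{2,0}\to0$. Let $\cP$ be either $\Delta_L$ on symmetric $2$-tensors or $D^2$ on spinor-valued $1$-forms, defined with respect to $\varphi_k$. Suppose that the numbers $\lambda_k$ are bounded below, and that
$$\sup\rho^\delta|u_k|=1,\qquad\sup\rho^{\delta+2}|(\cP+\lambda_k)u_k|\longrightarrow0 .$$
Then, along a subsequence, $\lambda_k\to\lambda\in\R$, and $u_k$ converges in $C^1$ over compact subsets of $Z^\circ$ to a non-zero smooth $\Or(2)$-invariant solution of $(\cP+\lambda)u=0$ on $S$.
\end{prop}

Here convergence means that we lift $u_k$ to $Y_k$, express it in terms of $\theta$ and of tensors on $Z$, and replace $\theta$ by $\eta$ in the limit.

\begin{proof}
Choose points $p_k$ at which $\rho^\delta|u_k|=1$, and put $\rho_k=\rho(p_k)$. We normalize $u_k$ to have norm one at $p_k$ and pass to subsequences freely. If $\lambda_k\rho_k^2\to\infty$, we multiply the metric by $\lambda_k$. Interior estimates then give a bounded non-zero solution of $(\Delta+1)u=0$ on $\R^7$, which is impossible. So $\lambda_k\rho_k^2$ converges to some $\lambda'$, and $\lambda'\geq0$ if $\rho_k\to0$. We multiply the metric by $\rho_k^{-2}$. Interior estimates give convergence in $C^1$ in the charts, and the limit geometry is read off from \eqref{regions}. There are three cases.

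If $\rho_k/\eps$ is bounded, we obtain a non-zero solution on $\R^3\times N$ which contradicts Lemma \ref{liouville}.

Suppose that $\rho_k/\eps\to\infty$ and $\rho_k\to0$. The rescaled circles have length $O(\eps/\rho_k)$. So the components of $u_k$ in the coframe $e^i,\theta,dy_i$ converge to functions on $\R^3\times(\R^3\setminus\{0\})$. These satisfy $(\Delta+\lambda')u=0$ and $|u|\leq C|y|^{-\delta}$. The set $\{y=0\}$ has codimension three and $\delta<1$, so the equation holds across it in the sense of distributions. A tempered solution is a polynomial, and the decay forces $u=0$. This is again a contradiction.

Hence $\rho_k$ is bounded below, and $\lambda_k$ converges. The circles shrink, so the limit $u$ is a circle invariant tensor on the part of $S$ over $Z^\circ$. It is non-zero, and it is $\sigma$-invariant because $u_k$ is defined on the quotient by $\sigma$. It satisfies $(\cP+\lambda)u=0$ and $|u|\leq C\,{\rm dist}(\cdot,L)^{-\delta}$. As before the equation holds across the preimage of $L$, so $u$ is smooth on $S$.
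\end{proof}

\begin{thm}\label{existence}
For large $k$ there is a metric $g_k=\bar g_k+h$ on $M_k$ with $\Ric(g_k)=6g_k$ and $\|h\|_{2,\delta}\leq C\eps$. It has property {\rm (a)} of Theorem \ref{main}.
\end{thm}

\begin{proof}
By Corollary \ref{invariant}, $\Delta_L-12$ has no kernel on the $\Or(2)$-invariant symmetric $2$-tensors of $S$. Proposition \ref{limit} and the Schauder estimates therefore give, for large $k$,
\begin{equation}\label{apriori}
\|u\|_{2,\delta}\leq C\,\|(\Delta_L-12)u\|_{0,\delta+2},
\end{equation}
with $C$ independent of $k$. The operator is elliptic and self-adjoint, so it is invertible. The same holds for all metrics sufficiently close to $\bar g_k$ in the norm $\|\cdot\|_{2,0}$.

For $g=\bar g_k+h$ consider the equation
\begin{equation}\label{deturck}
\Ric(g)-6g+\tfrac12L_Vg=0,
\end{equation}
where $V$ is DeTurck's vector field of $g$ with respect to $\bar g_k$. It has the form
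$$\tfrac12(\Delta_L-12)h=6\bar g_k-\Ric(\bar g_k)+Q(h),$$
where $Q$ is at least quadratic in $h$. Since $\rho\geq\eps$, we have $\|h\|_{2,0}\leq\eps^{-\delta}\|h\|_{2,\delta}$. As long as this is small,
$$\|Q(h)-Q(h')\|_{0,\delta+2}\leq C\eps^{-\delta}\big(\|h\|_{2,\delta}+\|h'\|_{2,\delta}\big)\|h-h'\|_{2,\delta}.$$
Lemma \ref{error} gives $\|\Ric(\bar g_k)-6\bar g_k\|_{0,\delta+2}\leq C\eps$. As $\delta<1$, the contraction principle yields a solution of \eqref{deturck} with $\|h\|_{2,\delta}\leq C\eps$. It is smooth by elliptic regularity, and $\|V\|_{1,1}\leq C\eps^{1-\delta}$.

We show that $g$ is Einstein. Let $B=\Ric(g)-6g=-\frac12L_Vg$. By diffeomorphism invariance, the linearization of the Ricci tensor in the direction $L_Vg$ is $L_V\Ric$. By the Bianchi identity, its linearization in the direction $-2B$ is $-\Delta_LB$. Hence
$$(\Delta_L-12)B=-L_VB,$$
where $\Delta_L$ now refers to $g$. Then \eqref{apriori} gives $\|B\|_{2,\delta}\leq C\eps^{1-\delta}\|B\|_{2,\delta}$, and so $B=0$ for large $k$. We put $g_k=g$.

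Let $\varphi_k$ be the pull-back of $\bar\varphi_k$ by the endomorphism $({\rm id}+\bar g_k^{-1}h)^{1/2}$. It induces $g_k$, and
\begin{equation}\label{phik}
\|\varphi_k-\bar\varphi_k\|_{2,\delta}\leq C\eps,\qquad\|\varphi_k-\bar\varphi_k\|_{2,0}\leq C\eps^{1-\delta}.
\end{equation}
So Proposition \ref{limit} applies to $g_k$. Suppose that for infinitely many $k$ there is a trace-free eigentensor with eigenvalue at most $12$. Then there is an invariant one on $S$, contrary to Corollary \ref{invariant}(b).

Suppose instead that there are eigenfunctions $f_k$ with eigenvalues in $(0,12]$. We apply the proposition to $f_kg_k$. By Corollary \ref{invariant}(a) the normalized functions converge to a non-zero constant. But they have mean zero and are bounded by $\rho^{-\delta}$, which is uniformly integrable for the normalized volume measures. So the limit has mean zero, a contradiction.
\end{proof}

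\section{\bf The Killing spinor}

It remains to show that $g_k$ is a proper nearly parallel $\G$ metric. In this section $\|\cdot\|$ is the $L^2$ norm for the volume measure of $g_k$, normalized to have total mass one. For $t\geq R\eps$ the set $\{\rho\leq t\}$ has measure at most $Ct^3$.

\begin{prop}\label{killing}
For large $k$ the metric $g_k$ has a non-zero real Killing spinor.
\end{prop}

\begin{proof}
By Lemma \ref{error} and \eqref{phik}, the unit spinor of $\varphi_k$ satisfies $|\tn s_{\varphi_k}|\leq C\eps\rho^{-1-\delta}$. Hence $\|\tn s_{\varphi_k}\|^2\leq C\eps^{3-2\delta}$, and the first eigenvalue of $\tn^*\tn=(D+\frac72)(D-\frac52)$ tends to zero. By Friedrich's inequality \cite{Fr80}, $D$ has no eigenvalue in $(-\frac72,\frac72)$. So there are spinors $s\neq0$ with
$$Ds=-\ell s,\qquad\ell=\tfrac72+\tau,\qquad0\leq\tau\longrightarrow0 .$$
Put $\Psi=\tn s$, so that $\|\Psi\|^2=\tau(6+\tau)\|s\|^2$. We must show that $\Psi=0$ for large $k$.

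Let $\gamma s$ be the spinor-valued $1$-form with components $e_i\cdot s$. Because $g_k$ is exactly Einstein, the Ricci identity $e_j\cdot R_{ji}=3e_i\cdot$ gives
$$D(\nabla s)=-\ell\,\nabla s+3\gamma s,\qquad D(\gamma s)=-2\nabla s+\ell\,\gamma s .$$
For $\Psi=\nabla s-\frac12\gamma s$ it follows that
\begin{equation}\label{Psi}
D^2\Psi=(\ell^2-6)\Psi,\qquad D\Psi=-(\tfrac52+\tau)\Psi-\tau\gamma s,\qquad e_i\cdot\Psi_i=-\tau s .
\end{equation}

Assume that $\Psi\neq0$ for infinitely many $k$, and scale $s$ so that $\sup\rho^\delta|\Psi|=1$. Then $\|\Psi\|$ is bounded, and $\tau\|s\|\leq\sqrt{\tau/6}\,\|\Psi\|\to0$. By the first equation in \eqref{Psi} and Proposition \ref{limit}, a subsequence converges to a non-zero smooth $\Or(2)$-invariant spinor-valued $1$-form on $S$. By the other two equations, the limit solves \eqref{RSeq} over $Z^\circ$, and hence everywhere. This contradicts Corollary \ref{invariant}(c).
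\end{proof}

Let $k$ be large and odd. By Lemma \ref{topology}, $M_k$ is simply connected with $b_2=1$, so it is not a sphere. If $g_k$ had two independent Killing spinors, it would be Sasaki Einstein \cite{Ba93}. As $b_2>0$, it would then be linearly unstable by \cite{SWW22}, contrary to Theorem \ref{existence}. So $g_k$ is proper. Finally, the order of $H^4(M_k;\Z[\frac12])$ tends to infinity with $k$. This completes the proof of the following result.

\begin{thm} $($Theorem \ref{main}$)$
For all large odd $k$, the manifold $(M_k,g_k)$ is a simply connected proper nearly parallel $\G$ manifold with $b_2=1$ and $b_3=0$, which is strictly stable and dynamically stable. Infinitely many homotopy types occur. \qed
\end{thm}

\end{document}
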